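\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ri}{{\rm i}}
\newcommand{\re}{{\rm e}}
\newcommand{\Otr}{{\Omega_{\rm tr}}}
\newcommand{\Gtr}{{\Gamma_{\rm tr}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Solving the two-dimensional Helmholtz equation\\ in almost-linear time under arbitrary trapping}
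\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the Helmholtz equation with piecewise-smooth coefficients outside a Lipschitz obstacle in $\R^d$, we prove that the linear system produced by a high-order finite-element method can be solved in $\cO(k^{2d-2+\varepsilon})$ operations, for all frequencies $k$ outside a set of density zero. Nothing is assumed about the rays. When $d=2$ this is optimal up to the $\varepsilon$, since the system has $\gtrsim k^2$ unknowns. When $d=3$ the cost is $k^{4+\varepsilon}$, against $k^6$ for nested dissection, and it drops to the almost-optimal $k^{3+\varepsilon}$ when the discrete problem satisfies the nontrapping bound. The algorithm is deterministic and uses numbers with $\cO(\log k)$ bits.

Strong trapping creates near-zero eigenvalues, which slow down Krylov methods. We allow the iteration to take about $k^{d-1}$ steps, and use a sampling theorem for waves in a variable medium to carry out each step in about $k^{d-1}$ operations.
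\end{abstract}

\section{Introduction}

\subsection{Preliminary definitions}

Let $d\in\{2,3\}$ and let $\Omega_-\Subset\Omega_1\subset\R^d$ be bounded Lipschitz open sets, where the obstacle $\Omega_-$ may be empty. Put $\Otr:=\Omega_1\setminus\overline{\Omega_-}$ and $\Gtr:=\partial\Omega_1$, and let $H^1_{0,D}$ consist of the functions in $H^1(\Otr)$ that vanish on $\partial\Omega_-$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and inner product, and $\|v\|_{H^1_k}^2:=\|\nabla v\|^2+k^2\|v\|^2$.

\begin{definition}[Piecewise-smooth coefficients]\label{def:coef}
Let $A$ be a real symmetric matrix function and $n$ a real function on $\Otr$, both bounded above and below by positive constants. They are \emph{piecewise smooth} if there is a compact set $\Sigma\supset\partial\Otr$ such that, with $\sd(x):=\operatorname{dist}(x,\Sigma)$,
\begin{equation}\label{eq:coef}
|\{x\in\Otr:\sd(x)<t\}|\le Ct\ \text{ for }t>0,
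\qquad
|\partial^\alpha A|+|\partial^\alpha n|\le C_\alpha\,\sd^{-|\alpha|}\ \text{ on }\Otr\setminus\Sigma\text{ for all }\alpha.
\end{equation}
\end{definition}

In particular, $A$ and $n$ may jump across finitely many Lipschitz interfaces. The Helmholtz operator and the sesquilinear form of its standard variational formulation are
\[
P:=-\nabla\cdot A\nabla-k^2n,\qquad
a(u,v):=\int_\Otr\big(A\nabla u\cdot\overline{\nabla v}-k^2nu\overline v\big)-\langle\cD(k)u,v\rangle_\Gtr .
\]
Here $\cD(k)$ is the outgoing Dirichlet-to-Neumann map (with $\Omega_1$ a ball), or $\cD(k)=\ri k$ (the impedance condition), or $\cD(k)=0$ (a closed cavity). In each case, for $k\ge1$,
\begin{equation}\label{eq:form}
|a(u,v)|\le C\|u\|_{H^1_k}\|v\|_{H^1_k}\quad\text{and}\quad\Re\langle\cD(k)v,v\rangle_\Gtr\le0 .
\end{equation}
Moreover $\cD$ is holomorphic, with $\Im\langle\cD(k)v,v\rangle_\Gtr\ge0$, for $\Re k>0$ and $\Im k\ge0$. For the Dirichlet-to-Neumann map, see \cite[Lemma 3.3]{MS10} and \cite[Lemma 4.2]{GMS21}.

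\begin{definition}[The finite-element system]\label{def:fem}
Let $0<\sigma<1/10$. Let $V_h\subset H^1_{0,D}$ be a Lagrange finite-element space of degree $p$ on a shape-regular, quasi-uniform mesh of width
\[
C^{-1}k^{-1-\sigma}\le h\le Ck^{-1-\sigma}.
\]
Elements within distance $Ch$ of $\Sigma$ may be curved, and the others are simplices. With the nodal basis normalised in $L^2$, we assume that the mass matrix and its inverse are bounded, and that $\|\nabla v\|\le Ch^{-1}\|v\|$ and $\|v\|_{L^\infty}\le Ch^{-d/2}\|v\|$ on $V_h$. Define $P_h:V_h\to V_h$ by $(P_hu,v)=a(u,v)$. The \emph{finite-element system} is
\begin{equation}\label{eq:system}
P_hu=f,\qquad u,f\in V_h.
\end{equation}
\end{definition}

This system has $\sim k^{d(1+\sigma)}$ unknowns.

\begin{definition}[Cost]\label{def:cost}
The input consists of the mesh, the mass matrix, the Galerkin matrix, and $f$. An \emph{operation} is an arithmetic operation, a comparison, a memory access, or an evaluation of $A$, $n$, $\sd$, or an elementary function at a point. An algorithm works \emph{in finite precision} if all numbers are rounded to $\cO(\log k)$ bits. We assume that the matrix of the boundary term $\langle\cD(k)u,v\rangle_\Gtr$ can be applied to a vector in $\cO(h^{1-d}\log^Ck)$ operations, with rounding errors amplified by at most a power of $k$.
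\end{definition}

The last assumption is automatic when $\cD(k)=\ri k$ or $0$. For the Dirichlet-to-Neumann map on a uniformly meshed circle the matrix is block circulant, and the assumption holds by the fast Fourier transform.

\subsection{The main results}

Constants may depend on $\sigma$, $p$, $M$, the domain, and the constants in the definitions above. They never depend on the frequency or on $f$.

\begin{theorem}[The cost at most frequencies, under arbitrary trapping]\label{thm:main1}
Given $\varepsilon,M>0$, let $\sigma$ be sufficiently small and then $p$ sufficiently large. Let $K$ be sufficiently large and use one space $V_h$ for all $k\in[K,2K]$. Then there is a set $\mathcal B\subset[K,2K]$ with
\[
|\mathcal B|\le CK^{1-\sigma}
\]
such that, for all $k\in[K,2K]\setminus\mathcal B$ and all $f$, the system \eqref{eq:system} has a unique solution, and this can be computed with relative $L^2$ error at most $k^{-M}$, in finite precision, using at most
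\[
Ck^{2d-2+\varepsilon}\ \text{ operations.}
\]
In particular, when $d=2$ the cost is at most $C(\dim V_h)^{1+\varepsilon}$.
\end{theorem}

Theorem \ref{thm:main1} follows from a bound at each individual frequency. This involves the \emph{weighted stability constant}
\begin{equation}\label{eq:tau}
\tau(k):=k\sup_{0\ne v\in V_h}\frac{\|(\sd+k^{-1})^{-1/2}v\|}{\|(\sd+k^{-1})^{1/2}P_hv\|}\ \le\ k^2\|P_h^{-1}\|.
\end{equation}

\begin{theorem}[The cost at a given frequency]\label{thm:main2}
Given $\varepsilon,M>0$, let $\sigma$ be sufficiently small and then $p$ sufficiently large. If $k$ is sufficiently large and $\tau(k)\le k^M$, then \eqref{eq:system} can be solved with relative $L^2$ error at most $k^{-M}$

(i) in finite precision, using at most $Ck^\varepsilon\big(k^d+\tau(k)\,k^{d-1}\big)$ operations, and

(ii) in exact arithmetic, using at most $Ck^{2d-2+\varepsilon}$ operations.
\end{theorem}

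\begin{lemma}[The size of $\tau$ at most frequencies]\label{lem:tau}
If one space $V_h$ is used for all $k\in[K,2K]$, then, for all $t>0$,
\[
\big|\{k\in[K,2K]:\tau(k)>t\}\big|\le C\,t^{-1}h^{-d}\log K .
\]
\end{lemma}

Thus Part (ii) of Theorem \ref{thm:main2} applies outside a subset of $[K,2K]$ whose measure is smaller than any prescribed power of $K^{-1}$. Part (i) and the inequality in \eqref{eq:tau} give the following.

\begin{corollary}[Almost-linear cost without strong trapping]\label{cor:weak}
In the setting of Theorem \ref{thm:main2}, if $\|P_h^{-1}\|\le Ck^{-1+\varepsilon}$, then the cost in finite precision is at most $Ck^{d+2\varepsilon}$, for both $d=2$ and $d=3$.
\end{corollary}

\begin{remark}[From the linear system to the differential equation]
Let $\rho(k)$ be $k$ times the $L^2\to L^2$ norm of the solution operator of the continuous problem. For smooth boundaries and interfaces, resolved by the mesh, and coefficients smooth up to them, the Galerkin solution is quasi-optimal once $(hk)^p\rho$ is small \cite{CN20,GS25}. In that case $\|P_h^{-1}\|\le C\rho/k$. Since $(hk)^p\sim k^{-p\sigma}$, this holds for large $p$ whenever $\rho$ is polynomially bounded, which for the scattering problem is the case at most frequencies \cite{LSW21}. The results above then bound the cost of computing a quasi-optimal approximation to the Helmholtz solution. Corollary \ref{cor:weak} covers the nontrapping bound $\rho\le C$, and also bounds with a logarithmic loss.
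\end{remark}

\begin{remark}[What is not proved]
We do not obtain almost-linear cost under strong trapping when $d=3$. Low-order elements are not covered, nor are frequencies at which $\|P_h^{-1}\|$ is superalgebraically large. The constants grow rapidly as $\varepsilon\to0$, and we make no claim about performance at moderate $k$.
\end{remark}

\subsection{Implications of the main results, and relation to earlier work}

A central goal in the numerical analysis of the Helmholtz equation is a solver whose cost stays close to the number of unknowns as $k\to\infty$; see the reviews \cite{EG12,GZ19}. Strong trapping is the hardest case. Galkowski, Marchand, and Spence \cite{GMS21} proved that quasimodes force the standard variational formulation to have near-zero eigenvalues, and \cite{MGSS22} studied how such eigenvalues increase the number of GMRES iterations. Theorem \ref{thm:main1} shows that, in two dimensions and at most frequencies, these eigenvalues do not increase the exponent in the cost. To our knowledge, an almost-linear bound had not been proved before for general variable coefficients and obstacles, even without trapping.

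\paragraph{Direct solvers.} For $\sim k^d$ unknowns, nested dissection \cite{Ge73} uses $\sim k^{3(d-1)}$ operations. Matrix multiplication with exponent $\omega$ reduces this to $k^{\omega(d-1)}$. The exponent in Theorem \ref{thm:main1} is the one that this approach would reach if $\omega$ were $2$.

\paragraph{Preconditioners.} Sweeping methods \cite{EY11,ZD16} and butterfly-compressed factorisations \cite{LGCL21} show nearly linear scaling in many experiments, but this has not been proved for general media. Iteration counts independent of $k$ have been proved for the shifted Laplacian with a small shift \cite{GGS15} and for two-level Schwarz methods \cite{GST26}. Each of these iterations requires the solution of another Helmholtz problem with $\gtrsim k^d$ unknowns.

\paragraph{Reduction of dimension.} For piecewise-constant coefficients, boundary integral equations have $\sim k^{d-1}$ unknowns and can be applied quickly \cite{Ro90}, so in that case the exponent in Theorem \ref{thm:main2}(ii) is to be expected. The point here is that such a reduction exists for variable coefficients, with conditioning controlled by $\tau$. Representing waves of nearly fixed frequency on anisotropic grids goes back to the wave-ray multigrid method of Brandt and Livshits \cite{BL97}. Our coarse space is also related to partition-of-unity and least-squares Trefftz methods \cite{MB96,MW99}, and to the space of $\sim k^{d-1/2}$ coherent states in \cite{CDI24}. Hadamard's parametrix and Huygens' principle have been combined with the butterfly algorithm in \cite{LQB14,LSBQ23}.

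\subsection{The ideas behind the proof of Theorem \ref{thm:main2}}

\paragraph{Local representation.} Cover $\Otr\setminus\Sigma$ by balls whose radii are a small multiple of their distance to $\Sigma$. Within one ball there are no reflections or conjugate points, and a local fundamental solution gives $u\approx QPu+Uu$. The first term can be computed from the data. The kernel of $U$ is a single oscillating wave, supported away from the diagonal.

\paragraph{Sampling.} Functions in the range of $U$ vary slowly along rays, once their oscillation is removed. We show that their $L^2$ inner products are determined, to any algebraic accuracy, by samples on a few hyperplanes. A ball of radius $r$ therefore needs only about $(kr)^{d-1}$ unknowns. In a thin layer around $\Sigma$ we keep all the finite-element unknowns, so that no analysis of glancing rays, corners, or interfaces is needed. The total is about $k^{d-1}$ unknowns.

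\paragraph{Iteration.} We determine these unknowns by minimising a weighted residual. Because sampling preserves norms, a bounded multiple of $k^{8\sigma}\tau$ steps of a Chebyshev iteration halves the residual. Heuristically, $\tau$ counts the balls that a wave crosses before it escapes. The sampling theorem also expresses the residual norm through values on hyperplanes. Each step is then a collection of oscillatory sums between $(d-1)$-dimensional sets, which the butterfly algorithm evaluates in almost-linear time.

\subsection{Outline of the rest of the paper}

Section \ref{sec:prelim} sets up the covering and recalls the tools that we use. Section \ref{sec:local} proves the sampling theorem and the local representation. Section \ref{sec:coarse} constructs the coarse problem, and \S\ref{sec:proofs} proves Lemma \ref{lem:tau} and Theorems \ref{thm:main1} and \ref{thm:main2}.

\section{Preliminary results}\label{sec:prelim}

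\subsection{Conventions}

We write $X=\cO^*(Y)$ if $X\le Ck^{C_d\sigma}Y$, where $C_d$ depends only on $d$. It is enough to prove the cost bounds with $\cO^*$ in place of the factor $k^\varepsilon$.

An error is \emph{negligible} if it is $\cO(k^{-N})$ relative to the norms of the inputs, where $N$ can be made arbitrarily large by increasing $p$ and the $k$-independent orders of the expansions and quadrature rules. We write $\approx$ for equality up to a negligible error. Factors $k^{C_d}$, and hence the choice among the norms that we use on $V_h$, do not affect this notion.

A function $v$ is \emph{$k$-smooth} if $\|\partial^\alpha v\|\le C_\alpha k^{C_d+|\alpha|}$ for all $\alpha$, again relative to the input. If such a $v$ is supported in $\{\sd\ge k^{-1}\}$, then its nodal interpolant satisfies
\begin{equation}\label{eq:interp}
I_hv\approx v\quad\text{in }H^1\text{ and in }L^\infty,
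\end{equation}
because $(hk)^p\le Ck^{-p\sigma}$. The trapezoidal rule has negligible error for a compactly supported integrand that is smooth on a scale $t$, if the spacing is $k^{-\sigma}t$. Similarly, Gauss quadrature on each element has negligible error for the product of a $k$-smooth function and an element of $V_h$.

A family of functions bounded in $C^\infty$ is \emph{computable} if, for all $N,\eta>0$, its members can be evaluated at a point with error $k^{-N}$ in $\cO(k^\eta)$ finite-precision operations. This property is preserved by products, composition, and differentiation (use finite differences). It is preserved by integration and by solving ordinary differential equations (use a method of high fixed order, with step a small negative power of $k$). It is also preserved by inverting maps $C^1$-close to the identity (use fixed-point iteration). All cut-off functions below are chosen computable.

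\subsection{A Whitney covering}\label{sec:whitney}

Fix a small $c_0>0$. Using dyadic cubes, cover $\Otr\setminus\Sigma$ by balls $B_j=B(x_j,r_j)$ with $r_j=c_0\sd(x_j)$, such that the concentric balls $10B_j$ have bounded overlap. Choose real $\chi_j\in C_c^\infty(B_j)$ with $\sum_j\chi_j^2=1$ and $|\partial^\alpha\chi_j|\le C_\alpha r_j^{-|\alpha|}$. Let
\begin{equation}\label{eq:weight}
\delta:=k^{-1+6\sigma},\quad J:=\{j:\sd(x_j)\ge2\delta\},\quad
\theta:=1-\sum_{j\in J}\chi_j^2,\quad r:=\delta\theta+\sum_{j\in J}r_j\chi_j^2 .
\end{equation}
Then $\theta=1$ on $\{\sd\le\delta\}$, $\theta=0$ on $\{\sd\ge3\delta\}$, and $r\sim\sd+\delta$. By \eqref{eq:tau},
\begin{equation}\label{eq:stab}
\|r^{-1/2}v\|\le C\tau k^{-1}\|r^{1/2}P_hv\|\quad\text{for all }v\in V_h.
\end{equation}
The local frequencies $\lambda_j:=kr_j$ satisfy, by \eqref{eq:coef},
\begin{equation}\label{eq:sum}
\sum_{j\in J}\lambda_j^d\le Ck^d,\qquad
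\sum_{j\in J}\lambda_j^{d-1}\le Ck^{d-1}\int_{\{\sd\ge\delta\}}\frac{dx}{\sd}\le Ck^{d-1}\log k .
\end{equation}
Any layer $\{\sd\le C\delta\}$ contains $\cO^*(k^{d-1})$ nodes of the mesh.

\subsection{Oscillatory operators}\label{sec:osc}

Here and in \S\ref{sec:local} we fix $j\in J$ and rescale $B_j$ to the unit ball. Then $r_j^2P$ becomes $-\nabla\cdot A\nabla-\lambda^2n$, which we again call $P$, where $ck^{6\sigma}\le\lambda=\lambda_j\le Ck$. In particular, errors $\cO(\lambda^{-\infty})$ are negligible. By \eqref{eq:coef}, the derivatives of order $\alpha\neq0$ of the rescaled coefficients are $\cO(c_0^{|\alpha|})$ on $B(0,30)$. We leave the coefficients unchanged on $B(0,20)$ and cut them off to constants outside $B(0,30)$. All estimates are uniform in $j$.

Let $\varphi(x,y)$ be the distance for the metric $nA^{-1}$. If $c_0$ is small, the exponential map is $C^1$-close to the Euclidean one. Hence $\varphi^2$ is smooth and computable on $B(0,10)^2$, and $A\nabla\varphi\cdot\nabla\varphi=n$ in either variable when $x\ne y$.

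\begin{definition}[Oscillatory operators]
An \emph{oscillatory operator} is an integral operator with kernel
\[
\lambda^{(d-1)/2}\re^{\pm\ri\lambda\varphi(x,y)}b(x,y),
\]
where $b$ is computable, bounded in $C^\infty$, and supported in $\{|x|,|y|\le9,\ |x-y|\ge1/2\}$.
\end{definition}

\begin{lemma}\label{lem:osc}
Let $T$ be an oscillatory operator. Then $\|T\|_{L^2\to L^2}\le C$, and $T^*$, $\lambda^{-1}\partial_iT$, and $\lambda^{-1}PT$ are oscillatory operators. If $m\in C_c^\infty(\R^d)$ is computable and $D:=-\ri\nabla$, then $m(D/\lambda)T$ and $Tm(D/\lambda)$ are oscillatory operators up to negligible, rapidly decaying kernels.
\end{lemma}

\begin{proof}
Off the diagonal, $\partial_x\partial_y\varphi$ has rank $d-1$. After a partition of unity, one of its minors of that size is bounded away from zero. Freeze the remaining coordinate of $x$ and of $y$ and apply the $L^2$ bound for nondegenerate oscillatory integrals \cite[Theorem 2.1.1]{So17}. This gains $\lambda^{-(d-1)/2}$ and proves the first claim. When $P$ is applied to the kernel, the term of order $\lambda^2$ vanishes by the eikonal equation. The claims about $T^*$ and $\partial_iT$ are immediate. The last claim is the stationary-phase expansion of $m(D/\lambda)(\re^{\pm\ri\lambda\varphi}b)$, whose terms are computable and supported in $\supp b$.
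\end{proof}

\subsection{The butterfly algorithm}

Let $1\le\lambda\le Ck$ and $s\in\{d-1,d\}$. A finite subset of a fixed bounded set is \emph{$s$-dimensional} if it has $\cO^*(\lambda^s)$ points and, for each $t\in(0,1]$, meets $\cO^*(t^{-s})$ cubes of the grid of side $t$. The next lemma is the butterfly algorithm of \cite{MiB96,CDY09,Yi09}. We include the proof, which is short when losses of $k^{C_d\sigma}$ are allowed.

\begin{lemma}[Fast oscillatory sums]\label{lem:butterfly}
Let $X$ and $Y$ be $s$-dimensional, and let $\Phi$ and $b$ be computable and bounded in $C^\infty$, with $\Phi$ real. Then the sums
\[
\sum_{y\in Y}\re^{\ri\lambda\Phi(x,y)}b(x,y)g_y,\qquad x\in X,
\]
can be computed with negligible error in $\cO^*(\lambda^s)$ operations.
\end{lemma}

\begin{proof}
Let $\beta:=\lceil k^\sigma\rceil$ and let $L\ge0$ be the least integer with $\beta^L\ge\lambda$. Then $L$ is bounded independently of $k$. At level $\ell=0,\dots,L$, consider the pairs $(Z,Z')$ of grid cubes such that $Z$ has side $\beta^{-\ell-1}$ and meets $X$, and $Z'$ has side $\beta^{\ell-L}$ and meets $Y$. There are $\cO^*(\beta^{(L+1)s})=\cO^*(\lambda^s)$ such pairs.

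Let $S_{Z'}(x)$ be the sum restricted to $y\in Z'$, and let $y'$ be the centre of $Z'$. Then
\[
\big|\partial_x^\alpha\big(\re^{-\ri\lambda\Phi(x,y')}S_{Z'}(x)\big)\big|
\le C_\alpha(1+\lambda\beta^{\ell-L})^{|\alpha|}\|g\|_{\ell^1(Z')}\le C_\alpha'\beta^{\ell|\alpha|}\|g\|_{\ell^1(Z')}.
\]
Interpolating this function by a polynomial, we recover $S_{Z'}$ on $Z$ from its values at $m^d$ nodes, with error $\cO(\beta^{-m})\|g\|_{\ell^1(Z')}$.

At level $0$ compute the nodal values by direct summation, at cost $\cO^*(|Y|)$. At level $\ell+1$ compute them by adding the interpolants for the parent of $Z$ and the at most $\beta^d$ children of $Z'$, at cost $\cO^*(1)$ per pair. At level $L$ there are $\cO(1)$ cubes $Z'$, and we evaluate the interpolants on $X$. Each level multiplies earlier errors by at most the Lebesgue constant of the nodes. The total error is therefore $\cO(\beta^{-m})\|g\|_{\ell^1}$, and $m$ is arbitrary.
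\end{proof}

To apply the lemma to an oscillatory kernel, we multiply $\varphi$ by a cut-off that equals one on $\supp b$ and vanishes near the diagonal.

\subsection{A Chebyshev iteration for least squares}

The following classical result (see \cite{Ne92}) needs no lower bound on the singular values. This matters because our coarse functions are redundant.

\begin{lemma}\label{lem:cheb}
Let $B$ be an operator between Hilbert spaces with $\|B\|\le\Lambda$. Let $W_{-1}=W_0=0$ and
\begin{equation}\label{eq:cheb}
W_{m+1}=2W_m-W_{m-1}+4\Lambda^{-2}\big((2m+1)B^*b-B^*BW_m\big),\qquad w^{(m)}:=\frac{W_m}{2m+1}.
\end{equation}
Then, for every $w$,
\[
\|b-Bw^{(m)}\|\le\|b-Bw\|+\frac{\Lambda\|w\|}{2m+1}.
\]
An error made in one step of \eqref{eq:cheb} is amplified by at most $m+1$ in the next $m$ steps.
\end{lemma}

\begin{proof}
Define the polynomial $R_m$ by
\[
R_m(\Lambda^2\sin^2\vartheta)=\frac{\sin((2m+1)\vartheta)}{(2m+1)\sin\vartheta}.
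\]
The three-term recurrence for $\sin((2m+1)\vartheta)$ gives $b-Bw^{(m)}=R_m(BB^*)b$. On $[0,\Lambda]$ we have $|R_m(t^2)|\le1$ and $|tR_m(t^2)|\le\Lambda/(2m+1)$. Writing $b=(b-Bw)+Bw$ gives the bound. Errors are propagated by the Chebyshev polynomials of the second kind in $I-2\Lambda^{-2}B^*B$, and the one of degree $m$ has norm at most $m+1$.
\end{proof}

\section{The sampling theorem and the local representation}\label{sec:local}

We work in the rescaled ball of \S\ref{sec:osc}. The semiclassical principal symbol of $\lambda^{-2}P$ is $\mathfrak p(x,\xi):=A(x)\xi\cdot\xi-n(x)$, and its zeros lie in a fixed annulus $c\le|\xi|\le C$.

Since $A$ is close to a constant positive matrix, this annulus is covered by boundedly many balls $O_\nu$ of diameter at most one with the following property: for some index $i=i(\nu)$,
\begin{equation}\label{eq:transversal}
|(A(x)\xi)_i|\ge c\quad\text{for all }x\in\R^d\text{ and }\xi\in O_\nu .
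\end{equation}
That is, rays with momentum in $O_\nu$ cross the hyperplanes $x_i={\rm const}$ transversally. Choose real $m_\nu\in C_c^\infty(O_\nu)$ with $\sum_\nu m_\nu^2=1$ near the annulus.

Let $Y_\nu$ be the rectangular lattice with spacing $k^{-\sigma}$ in the direction $i(\nu)$ and spacing $\lambda^{-1}$ in the other directions. The set $Y_\nu\cap B(0,10)$ is $(d-1)$-dimensional. Define the \emph{sampling operator}
\[
\sS u:=\Big((k^{-\sigma}\lambda^{1-d})^{1/2}\,\big(m_\nu(D/\lambda)u\big)(y)\Big)_{\nu,\ y\in Y_\nu\cap B(0,10)} .
\]
It takes values in a Euclidean space of dimension $\cO^*(\lambda^{d-1})$, whose norm we denote by $|\cdot|$.

\begin{lemma}[Sampling theorem]\label{lem:sampling}
If $T_1$ and $T_2$ are oscillatory operators, then
\[
T_2^*\,\sS^*\sS\,T_1\approx T_2^*T_1\quad\text{as operators on }L^2 .
\]
In particular, $\sS T$ and $T\sS^*$ are uniformly bounded for every oscillatory operator $T$.
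\end{lemma}

\begin{proof}
Let $u=T_1g_1$ and $v=T_2g_2$ with $\|g_1\|=\|g_2\|=1$, and let $\mathcal L:=\lambda^{-1}P$. By Lemma \ref{lem:osc},
\begin{equation}\label{eq:shell}
\|\mathcal L^\ell u\|+\|\mathcal L^\ell v\|\le C_\ell\quad\text{for all }\ell\ge0,
\end{equation}
and the samples outside $B(0,10)$ are negligible. We may therefore sum over the whole of each lattice.

The function $F_\nu:=(m_\nu(D/\lambda)u)\overline{(m_\nu(D/\lambda)v)}$ has Fourier transform supported in $\{|\xi|\le\lambda\}$. In the Poisson summation formula for $Y_\nu$, only dual vectors parallel to the coordinate vector $e_{i(\nu)}$ contribute. Thus
\begin{equation}\label{eq:poisson}
(\sS u,\sS v)\approx\sum_\nu\ \sum_{q\in2\pi k^\sigma\mathbb Z,\ |q|\le\lambda}\ \int\re^{\ri qx_{i(\nu)}}F_\nu\,dx .
\end{equation}
The terms with $q=0$ add up to $(\sum_\nu m_\nu^2(D/\lambda)u,v)$. The operator $(\lambda^{-2}P)^\ell$ is elliptic on $\supp(1-\sum_\nu m_\nu^2)$, and $(\lambda^{-2}P)^\ell u=\cO(\lambda^{-\ell})$ by \eqref{eq:shell}. Hence these terms equal $(u,v)+\cO(\lambda^{-\infty})$.

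Now fix $\nu$ and $q\ne0$, and put $i=i(\nu)$ and $s=q/\lambda\in[-1,1]$. Let $\Op$ denote quantisation with semiclassical parameter $\lambda^{-1}$. Call a symbol \emph{admissible} if it is bounded in $C^\infty(\R^{2d})$ and is supported where both $\xi$ and $\xi+se_i$ lie in $\supp m_\nu$. For such $b$, let
\[
\mathcal I(b;u,v):=\big(\re^{\ri qx_i}\Op(b)u,v\big).
\]
The integral in \eqref{eq:poisson} is of this form, with $b=m_\nu(\xi+se_i)m_\nu(\xi)$. Since $O_\nu$ is convex, \eqref{eq:transversal} shows that
\[
\mathfrak p_s(x,\xi):=\frac{\mathfrak p(x,\xi+se_i)-\mathfrak p(x,\xi)}{s}=2\big(A(x)(\xi+\tfrac s2e_i)\big)_i
\]
is bounded away from zero on $\supp b$. So $b_1:=b/\mathfrak p_s$ is admissible.

The operator $\re^{-\ri qx_i}\mathcal L\re^{\ri qx_i}-\mathcal L$ equals $q\Op(\mathfrak p_s)$ plus multiplication by a function bounded in $C^\infty$. The commutator $[\mathcal L,\Op(b_1)]$ has a bounded symbol. Since $|q|\le\lambda$, the symbol calculus \cite[Chapter 4]{Zw12} gives
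\[
\big[\mathcal L,\re^{\ri qx_i}\Op(b_1)\big]=\re^{\ri qx_i}\big(q\Op(b)+\Op(b_2)\big)+\cO(\lambda^{-\infty})
\]
with $b_2$ admissible. As $\mathcal L$ is symmetric,
\[
q\,\mathcal I(b;u,v)=\mathcal I(b_1;u,\mathcal Lv)-\mathcal I(b_1;\mathcal Lu,v)-\mathcal I(b_2;u,v)+\cO(\lambda^{-\infty}).
\]
By \eqref{eq:shell}, each term on the right is of the same type as $\mathcal I(b;u,v)$. Iterating, we find that $\mathcal I(b;u,v)=\cO(|q|^{-\ell})$ for every $\ell$. Since $|q|\ge2\pi k^\sigma$, the sum over $q\ne0$ is negligible.

The last claim follows by taking $T_1=T_2=T$ and $T_1=T_2=T^*$.
\end{proof}

\begin{lemma}[Local representation]\label{lem:rep}
Let $\chi$ be the rescaled $\chi_j$. There are oscillatory operators $T,T'$ and a linear operator $\cQ$, with the ranges of $T$ and $\cQ$ supported in $\supp\chi$, such that for every $v$ that is $k$-smooth in the original variables,
\begin{equation}\label{eq:rep}
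\chi^2v\approx\cQ Pv+T\sS^*(\sS T'v)\quad\text{in }L^\infty .
\end{equation}
If point values of $Pv$ are available up to negligible errors, at cost $\cO^*(1)$ each, then $\cQ Pv$ can be evaluated on a $d$-dimensional set, with negligible error, in $\cO^*(\lambda^d)$ operations.
\end{lemma}

\begin{proof}
Hadamard's construction \cite[\S17.4]{Ho85}, applied to $n^{-1}P$, gives
\[
G(x,y)=\sum_{\ell=0}^{L}a_\ell(x,y)\Big(\frac{\varphi}{\lambda}\Big)^{\ell+1-d/2}H^{(1)}_{\ell+1-d/2}(\lambda\varphi),
\qquad P_yG(x,\cdot)=\delta_x+\cO(\lambda^{d/2-1-L})_{L^\infty}.
\]
Here $\delta_x$ is the Dirac mass at $x$. The $a_\ell$ are smooth and independent of $\lambda$. They are obtained by finitely many differentiations and integrations along geodesics, and so are computable. Recall also that $\re^{-\ri z}H^{(1)}_\mu(z)$ is a symbol of order $-1/2$ for $z\ge1$, and can be evaluated by quadrature of its Laplace integral.

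Let $\alpha$ be smooth, with $\alpha=1$ on $[0,1]$ and $\alpha=0$ on $[2,\infty)$. Let $Q$ have kernel $\alpha(|x-y|)G$ and let $U$ have kernel $-[P_y,\alpha(|x-y|)]G$. Integration by parts gives
\begin{equation}\label{eq:huygens}
v\approx QPv+Uv\quad\text{on }B(0,4).
\end{equation}
Choose $\widetilde\chi\in C_c^\infty(B(0,4))$ equal to one on $B(0,3)$, and set
\[
T:=\chi^2U,\qquad T':=\widetilde\chi U,\qquad\cQ:=\chi^2Q+T\widetilde\chi Q.
\]
For $1\le|x-y|\le2$, $G$ is $\lambda^{(d-3)/2}\re^{\ri\lambda\varphi}$ times a function bounded in $C^\infty$, and the commutator is a first-order operator. Hence $T$ and $T'$ are oscillatory operators. Since $T=T\widetilde\chi$, two applications of \eqref{eq:huygens} give $\chi^2v\approx\cQ Pv+TT'v$. Lemma \ref{lem:sampling} allows us to replace $TT'$ by $T\sS^*\sS T'$. It applies equally with derivatives of $T$ in place of $T$, so the error is negligible in $L^\infty$. This proves \eqref{eq:rep}.

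To evaluate $QPv$, split the kernel smoothly into pieces supported where $|x-y|\sim t$, with $t$ dyadic. Since $\int_{|x-y|<t}|G|\,dy\le Ct$, we can discard those with $t<k^{-N}$, which leaves $\cO(\log k)$ pieces. Integrate each by the trapezoidal rule with spacing $k^{-\sigma}\min(t,\lambda^{-1})$.

If $t<\lambda^{-1}$, this costs $\cO^*(1)$ per target point. If $t\ge\lambda^{-1}$, divide the targets among $\cO(t^{-d})$ cubes of side $t$ and rescale each cube to unit size. The rescaled phase $\varphi/t$ is bounded in $C^\infty$ on the support of the piece, and so is the amplitude after division by a fixed power of $k$. Lemma \ref{lem:butterfly} applies with $s=d$ and frequency $\lambda t$. It costs $\cO^*((\lambda t)^d)$ per cube, plus $\cO^*(1)$ per target for the final evaluation. The total is $\cO^*(\lambda^d)$.

Finally, $\widetilde\chi QPv\approx\widetilde\chi v-T'v$ is smooth on the scale $\lambda^{-1}$. So $T$ can be applied to it by the trapezoidal rule and Lemma \ref{lem:butterfly}.
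\end{proof}

\section{The coarse problem}\label{sec:coarse}

We return to the original variables. We transfer the operators of \S\ref{sec:local} to each $B_j$ by the $L^2$-unitary rescaling and denote them by $\sS_j$, $T_j$, $T_j'$, and $\cQ_j$. The factor $r_j^2$ relating the two meanings of $P$ is included in $\cQ_j$.

\subsection{Locality and consistency}

Call a matrix indexed by the nodes \emph{short-range} if, apart from the boundary term on $\Gtr$, it couples only nodes at distance at most $C/k$. Since $\Gtr\subset\Sigma$, multiplication by such a matrix changes the values of $\sd$ on the support of a vector by at most $C/k$.

Suppose that $\mathbf X$ is short-range and $\Re\mathbf X\ge\gamma\ge ck^{-2\sigma}\|\mathbf X\|$. With $\mu:=c^2k^{-4\sigma}/\gamma$ we have $\|I-\mu\mathbf X\|^2\le1-c^2k^{-4\sigma}$, and so
\begin{equation}\label{eq:richardson}
\mathbf X^{-1}\approx\mu\sum_{0\le\ell\le k^{5\sigma}}(I-\mu\mathbf X)^\ell .
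\end{equation}
The right-hand side changes the values of $\sd$ by at most $Ck^{-1+5\sigma}=o(\delta)$. It can be applied in $\cO^*(k^d)$ operations, and in $\cO^*(k^{d-1})$ operations to vectors supported in a layer $\{\sd\le C\delta\}$. This applies to the mass matrix. Hence $P_h$ has the same three properties, up to negligible errors.

If $v$ is $k$-smooth and supported in $\{\sd\ge\delta/10\}$, then
\begin{equation}\label{eq:consistent}
P_hI_hv\approx Pv\quad\text{in }L^2\text{ and in }L^\infty .
\end{equation}
Indeed, for $\phi\in V_h$,
\[
(P_hI_hv-I_hPv,\phi)=a(I_hv-v,\phi)+(Pv-I_hPv,\phi).
\]
This is negligible by \eqref{eq:form}, \eqref{eq:interp}, and the inverse inequality. Thus $P_hI_hv\approx I_hPv\approx Pv$.

\subsection{A smoothing step}

Lemma \ref{lem:rep} applies to smooth functions, whereas the solution of \eqref{eq:system} is an arbitrary element of $V_h$. We remove its rough part by solving a coercive problem. The device of making the Helmholtz form coercive by adding a smoothing operator is taken from \cite{GS25}.

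\begin{lemma}\label{lem:smooth}
There is a linear map $R_h:V_h\to V_h$, which can be applied with negligible error in $\cO^*(k^d)$ operations, with the following property. For $u\in V_h$, the function $u':=u-R_hP_hu$ satisfies
\[
\|r^{-1/2}u'\|\le C\|r^{-1/2}u\|\quad\text{and}\quad u'\approx v+z,
\]
where $v$ is $k$-smooth and supported in $\{\sd\ge\delta/10\}$, and $z\in V_h$ is supported in $\{\sd\le\delta/2\}$.
\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(B(0,1))$ be even and nonnegative with integral one. Let $\Psi$ be convolution with $(k/c_1)^d\psi(kx/c_1)$, where $0<c_1<1/2$. Let $\zeta$ be the sum of the $\chi_j^2$ with $\sd(x_j)\ge2/k$, so that $\zeta=0$ on $\{\sd\le1/k\}$ and $\zeta=1$ on $\{\sd\ge3/k\}$. Put
\[
\sK:=C_1k^2\big(\Psi\zeta\Psi+1-\zeta\big).
\]
Since $\|\zeta^{1/2}(\phi-\Psi\phi)\|\le c_1k^{-1}\|\nabla\phi\|$, we have
\[
k^2\|\phi\|^2\le2c_1^2\|\nabla\phi\|^2+2C_1^{-1}(\sK\phi,\phi).
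\]
Take $C_1=2(1+\sup n)$ and $c_1$ small. By \eqref{eq:form}, the form $a_+:=a+(\sK\cdot,\cdot)$ is then continuous and coercive in $H^1_k$, uniformly in $k$.

For $g\in L^2$, define $R_hg\in V_h$ by $a_+(R_hg,\phi)=(g,\phi)$ for all $\phi\in V_h$. The matrix of $a_+$ is short-range, and the extra entries are computed by quadrature on the simplices and from the mass matrix. Its real part is at least $ck^2$ and its norm is at most $Ch^{-2}$. Thus \eqref{eq:richardson} applies and gives the bound on the cost.

By construction, $u'=R_h\sK u$. The operator $R_h\sK$ is uniformly bounded on $L^2$ and, up to a negligible error, changes the values of $\sd$ by $o(\delta)$. Splitting $u$ over the layers $\{\sd<\delta\}$ and $\{2^\ell\delta\le\sd<2^{\ell+1}\delta\}$, on each of which $r$ is comparable to a constant, we obtain the weighted bound.

Write $\sK u=g_0+g_1$, where $g_1$ is the sum of the $\chi_j^2\sK u$ with $\sd(x_j)\ge\delta/4$. Then $g_0$ is supported in $\{\sd\le\delta/3\}$, and so $R_hg_0\approx z$ with $z$ as claimed.

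Near the balls contributing to $g_1$ we have $\sK=C_1k^2\Psi^2$. In particular, each $\chi_j^2\sK u$ is $k$-smooth. After rescaling such a ball, $k^{-2}(P+\sK)$ is a semiclassical pseudodifferential operator with parameter $(kr_j)^{-1}\le Ck^{-6\sigma}$ and principal symbol
\[
A\xi\cdot\xi-n+C_1\widehat\psi(c_1\xi)^2\ge c\,(1+|\xi|^2).
\]
The inequality follows from $|1-\widehat\psi(c_1\xi)|\le c_1|\xi|$. The elliptic parametrix therefore gives a $k$-smooth $v_j$, supported in $2B_j$, with $(P+\sK)v_j\approx\chi_j^2\sK u$. Let $v:=\sum_jv_j$. Then $a_+(v,\cdot)\approx(g_1,\cdot)$, and coercivity and \eqref{eq:interp} give $R_hg_1\approx v$.
\end{proof}

\subsection{The coarse space}

Let $V_{\rm layer}$ be the span of the nodal basis functions supported in $\{\sd\le4\delta\}$. For $w_0\in V_{\rm layer}$, let $|w_0|\sim\|w_0\|$ be the Euclidean norm of its coefficients. Let $\mathcal W$ be the space of vectors $w=(w_0,(w_j)_{j\in J})$, with $w_0\in V_{\rm layer}$ and $w_j$ in the target space of $\sS_j$. We give it the norm
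\[
\|w\|_{\mathcal W}^2:=\delta^{-1}|w_0|^2+\sum_{j\in J}r_j^{-1}|w_j|^2 .
\]
By \eqref{eq:sum}, $\dim\mathcal W=\cO^*(k^{d-1})$. Define $E:\mathcal W\to V_h$ and $B:\mathcal W\to L^2(\Otr)$ by
\[
Ew:=w_0+\sum_{j\in J}I_h\big(T_j\sS_j^*w_j\big),\qquad Bw:=k^{-1}r^{1/2}P_hEw .
\]

\begin{lemma}[The solution has a coarse representation of controlled norm]\label{lem:approx}
Let $P_hu=f$. From $f$ one can compute, in $\cO^*(k^d)$ operations, a function $u_0\in V_h$ such that, for some $w\in\mathcal W$,
\[
u\approx u_0+Ew\quad\text{and}\quad\|w\|_{\mathcal W}\le C\|r^{-1/2}u\|.
\]
The error here is negligible relative to $\|u\|$.
\end{lemma}

\begin{proof}
Let $u'\approx v+z$ be as in Lemma \ref{lem:smooth}, and compute $f':=f-P_hR_hf=P_hu'$. By the locality of $P_h$, the function $P_hz$ is negligible on $\{\sd\ge\delta\}$. Hence, by \eqref{eq:consistent}, $f'\approx Pv$ pointwise on $10B_j$ for every $j\in J$. By Lemma \ref{lem:rep} and \eqref{eq:sum}, in $\cO^*(k^d)$ operations we can therefore compute
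\[
u_0\approx R_hf+\sum_{j\in J}I_h(\cQ_jPv).
\]
Set $w_0:=z+I_h(\theta v)\in V_{\rm layer}$ and $w_j:=\sS_jT_j'v$. Apply $I_h$ to $v=\theta v+\sum_{j\in J}\chi_j^2v$ and use \eqref{eq:rep}. This gives
\[
u=R_hf+u'\approx R_hf+z+I_hv\approx u_0+Ew .
\]
Since $\theta=1$ on $\supp z$, we have $w_0\approx\theta u'$. By Lemma \ref{lem:sampling}, $|w_j|\le C\|v\|_{L^2(10B_j)}$, and $v\approx u'$ on $10B_j$. By bounded overlap, $\|w\|_{\mathcal W}$ is at most $C\|r^{-1/2}u'\|$ plus a negligible error. Lemma \ref{lem:smooth} completes the proof.
\end{proof}

\begin{lemma}[Norm and cost of the coarse operator]\label{lem:fast}
We have $\|B\|\le Ck^{8\sigma}$. Up to negligible errors,

(i) $Ew$, and $B^*(r^{1/2}g)$ for $g\in V_h$, can be computed in $\cO^*(k^d)$ operations, and

(ii) $B^*Bw$ can be computed in $\cO^*(k^{d-1})$ operations.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:osc}, $\widetilde T_j:=k^{-1}r_jPT_j$ is an oscillatory operator for the ball $B_j$, with range supported in $B_j$. By \eqref{eq:consistent},
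\begin{equation}\label{eq:B}
k^{-1}P_hEw\approx k^{-1}P_hw_0+\sum_{j\in J}r_j^{-1}\widetilde T_j\sS_j^*w_j .
\end{equation}
Since $\|\widetilde T_j\sS_j^*\|\le C$ and $r\sim r_j$ on $B_j$, the sum contributes at most $C\|w\|_{\mathcal W}$ to $\|Bw\|$. The first term is negligible outside $\{\sd\le5\delta\}$, and $r\le C\delta$ on that set. It therefore contributes at most
\[
Ck^{-1}\delta h^{-2}\|w\|_{\mathcal W}\le Ck^{8\sigma}\|w\|_{\mathcal W}.
\]

(i) Up to normalising factors, the nodal values of $T_j\sS_j^*w_j$ are sums, over the lattice points, of the kernels of the operators $T_jm_\nu(D/k)$. By Lemma \ref{lem:osc}, we can use Lemma \ref{lem:butterfly} with $s=d$, and the total cost is $\cO^*(k^d)$ by \eqref{eq:sum}.

By \eqref{eq:B}, the $j$th component of $B^*(r^{1/2}g)$ is $\sS_j\widetilde T_j^*(rg)$. Quadrature on each element turns this into a sum of the same kind. The layer component requires one multiplication by the mass matrix with weight $r$ and one by the adjoint of the matrix of $P_h$.

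(ii) Let $J':=\{i\in J:\sd(x_i)\ge10\delta\}$ and $r_{\rm near}:=r-\sum_{i\in J'}r_i\chi_i^2$. Then $r_{\rm near}$ is supported in $\{\sd\le11\delta\}$, and
\begin{equation}\label{eq:split}
\|Bw\|^2=k^{-2}\big\|r_{\rm near}^{1/2}P_hEw\big\|^2+\sum_{i\in J'}r_i\big\|\chi_ik^{-1}P_hEw\big\|^2 .
\end{equation}
We treat the two quadratic forms separately.

Up to a negligible error, the first depends only on the nodal values of $Ew$ in $\{\sd\le12\delta\}$. The balls $B_j$, $j\in J$, that meet this layer have $\lambda_j\le Ck^{6\sigma}$. Each of these $\cO^*(k^{d-1})$ values is therefore a sum of $\cO^*(1)$ terms. The matrix of the first form is a product of this evaluation map, $P_h$, the mass matrix with weight $r_{\rm near}$, and adjoints. By \eqref{eq:richardson}, it can be applied in $\cO^*(k^{d-1})$ operations.

For $i\in J'$, the function $\chi_iP_hw_0$ is negligible. Only boundedly many $B_j$ meet $B_i$, and for these $r_j/r_i=1+\cO(c_0)$. Thus $\chi_i\widetilde T_j$ is an oscillatory operator for the ball $B_i$ as well. By \eqref{eq:B} and Lemma \ref{lem:sampling}, the second form in \eqref{eq:split} equals $\sum_{i\in J'}|(\mathbf Zw)_i|^2$ up to a negligible error, where
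\[
(\mathbf Zw)_i:=r_i^{1/2}\sum_{j:\,B_j\cap B_i\ne\emptyset}r_j^{-1}\,\sS_i\chi_i\widetilde T_j\sS_j^*\,w_j .
\]
By Lemma \ref{lem:osc}, the matrix $\sS_i\chi_i\widetilde T_j\sS_j^*$ consists of boundedly many blocks, each of which is a multiple of an oscillatory kernel evaluated on two $(d-1)$-dimensional sets. By Lemma \ref{lem:butterfly} with $s=d-1$, this matrix and its adjoint can be applied in $\cO^*(\lambda_i^{d-1})$ operations. By \eqref{eq:sum}, $\mathbf Z^*\mathbf Z$ can be applied in $\cO^*(k^{d-1})$ operations.

The norm of a Hermitian matrix is the supremum of the modulus of its quadratic form on the unit sphere. The sum of the two matrices therefore differs negligibly from $B^*B$.
\end{proof}

\section{Proofs of Lemma \ref{lem:tau} and Theorems \ref{thm:main1} and \ref{thm:main2}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main2}}

Choose $\sigma$ so small that all the factors $k^{C_d\sigma}$ below are at most $k^\varepsilon$. Then choose $p$ and the orders of the expansions so that the exponent $N$ in the negligible errors is large in terms of $M$ and $d$. We show how to compute from $f$ a function $\widetilde u\in V_h$ with
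\begin{equation}\label{eq:halve}
\|r^{1/2}(f-P_h\widetilde u)\|\le\tfrac12\|r^{1/2}f\| .
\end{equation}
We then repeat the computation with the residual in place of $f$. Since $\|P_h\|$ and $\|P_h^{-1}\|$ are bounded by powers of $k$, the required accuracy is reached after $\cO(\log k)$ repetitions.

Let $u=P_h^{-1}f$ and $F:=k^{-1}\|r^{1/2}f\|$. Compute $u_0$ from Lemma \ref{lem:approx} and put $b:=k^{-1}r^{1/2}(f-P_hu_0)$. For any $\widetilde w\in\mathcal W$, the function $\widetilde u:=u_0+E\widetilde w$ satisfies
\[
k^{-1}r^{1/2}(f-P_h\widetilde u)=b-B\widetilde w .
\]
It is therefore enough to find $\widetilde w$ with $\|b-B\widetilde w\|\le F/3$ and $\|\widetilde w\|_{\mathcal W}\le k^{C(d,M)}F$. The second condition ensures that the error in evaluating $E\widetilde w$ is harmless.

By \eqref{eq:stab} and the bound $\tau\le k^M$, errors that are negligible relative to $\|u\|$ are negligible relative to $F$. Lemma \ref{lem:approx} and \eqref{eq:stab} thus give a vector $w$ with
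\begin{equation}\label{eq:good}
\|b-Bw\|\le F/8\quad\text{and}\quad\|w\|_{\mathcal W}\le C\tau F .
\end{equation}

\paragraph{Part (i).} Run \eqref{eq:cheb} with $\Lambda=Ck^{8\sigma}$. By Lemma \ref{lem:cheb} and \eqref{eq:good}, $\|b-Bw^{(m)}\|\le F/4$ once $m\ge Ck^{8\sigma}\tau$. By Lemma \ref{lem:fast}, each step costs $\cO^*(k^{d-1})$. The quantities $u_0$, $B^*b$, and $Ew^{(m)}$ are computed only once and cost $\cO^*(k^d)$. The total is $\cO^*(k^d+\tau k^{d-1})$. It is not necessary to know $\tau$, since we can double $m$ until \eqref{eq:halve} is observed.

By the last statement of Lemma \ref{lem:cheb}, both the size of the iterates and the amplification of errors are bounded by a fixed power of $mk$. Since $m\le Ck^{M+1}$, the negligible errors in $B^*b$ and $B^*B$ remain negligible, and $\widetilde w=w^{(m)}$ has the required properties.

The same reasoning applies to rounding errors. The recurrence \eqref{eq:richardson} iterates a contraction, and \eqref{eq:cheb} amplifies errors polynomially. Everything else consists of evaluating computable functions and of a $k$-independent number of linear maps whose sizes and entries are bounded by powers of $k$. Rounding errors are therefore amplified by at most a power of $k$, and $\cO(\log k)$ bits suffice.

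\paragraph{Part (ii).} Let $\eta:=k^{-M-1}$ and let $w_\eta$ solve $(B^*B+\eta^2)w_\eta=B^*b$. This vector minimises $\|b-B\,\cdot\,\|^2+\eta^2\|\cdot\|_{\mathcal W}^2$. By \eqref{eq:good}, for large $k$,
\[
\|b-Bw_\eta\|\le F/4\quad\text{and}\quad\|w_\eta\|_{\mathcal W}\le F/\eta .
\]
The algorithm of Lemma \ref{lem:fast}(ii) applies a fixed linear map $\mathbf G\approx B^*B$. Reversing its steps applies $\mathbf G^*$ at the same cost. The matrix $\frac12(\mathbf G+\mathbf G^*)+\eta^2$ is Hermitian and, for $N$ large, positive definite. In exact arithmetic, the conjugate gradient method solves a system with this matrix in at most $\dim\mathcal W=\cO^*(k^{d-1})$ steps, each costing $\cO^*(k^{d-1})$. With the computed $B^*b$ as right-hand side, the solution differs negligibly from $w_\eta$. The total cost is $\cO^*(k^d+k^{2d-2})=\cO^*(k^{2d-2})$. \qed

\subsection{Proof of Lemma \ref{lem:tau}}

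This is an instance of the weak-type estimate for boundary values of dissipative operator functions, which goes back to de Branges and Naboko; see \cite[\S3]{AENSS06}. We give a direct proof in the present finite-dimensional setting.

Define $W:V_h\to L^2(\Otr)$ by $Wv:=(\sd+K^{-1})^{-1/2}v$. If $(\phi_i)$ is an orthonormal basis of $V_h$, then the $L^\infty$ inverse inequality gives $\sum_i|\phi_i(x)|^2\le Ch^{-d}$. Hence, by \eqref{eq:coef}, the Hilbert--Schmidt norm of $W$ satisfies
\begin{equation}\label{eq:HS}
\|W\|_{\rm HS}^2\le Ch^{-d}\int_\Otr\frac{dx}{\sd+K^{-1}}\le Ch^{-d}\log K .
\end{equation}

For $\Im z>0$, let $P_h(z)$ be the operator $P_h$ with $k=\sqrt z$ in the first quadrant. Since $\Im\cD(k)\ge0$,
\[
\Im(P_h(z)v,v)\le-c\,\Im z\,\|v\|^2 .
\]
Therefore $H(z):=WP_h(z)^{-1}W^*$ is holomorphic and of finite rank. It has $\Im H\ge0$, and its trace norm is at most $C\|W\|_{\rm HS}^2/\Im z$. Since $\det P_h$ is holomorphic near the positive axis, $H$ extends continuously to all but finitely many points of $[K^2,4K^2]$. Every $g\in V_h$ satisfies $g=W^*((\sd+K^{-1})^{1/2}g)$, and so
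\begin{equation}\label{eq:tauH}
\tau(k)\le CK\|H(k^2)\| .
\end{equation}

Given $s>0$, let $X(z):=I-\ri H(z)/s$. Then
\[
X^*X=I+s^{-2}H^*H+2s^{-1}\Im H\ge I+s^{-2}H^*H .
\]
Thus $\Theta(z):=\log|\det X(z)|$ is harmonic in the upper half plane, and
\[
\Theta(z)\ge\tfrac12\log\big(1+s^{-2}\|H(z)\|^2\big)\ge0,\qquad
\Theta(\ri y)\le\frac{C\|W\|_{\rm HS}^2}{sy}.
\]
A nonnegative harmonic function dominates the Poisson integral of its boundary values. Apply this at $\ri y$, multiply by $y$, and let $y\to\infty$. We obtain
\[
\frac{\log2}{2}\,\big|\{z\in[K^2,4K^2]:\|H(z)\|>s\}\big|\le\int_{K^2}^{4K^2}\Theta(z)\,dz\le\frac{C\|W\|_{\rm HS}^2}{s}.
\]
Take $s=t/(CK)$ and change variables to $k=\sqrt z$, which divides the measure by at least $2K$. The lemma now follows from \eqref{eq:HS} and \eqref{eq:tauH}. \qed

\subsection{Proof of Theorem \ref{thm:main1}}

Let $t:=K^{d-1+(d+2)\sigma}$ and $\mathcal B:=\{k\in[K,2K]:\tau(k)>t\}$. By Lemma \ref{lem:tau},
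\[
|\mathcal B|\le CK^{1-2\sigma}\log K\le CK^{1-\sigma}.
\]
For $k\notin\mathcal B$, the operator $P_h$ is invertible and $\tau(k)\le t\le k^d$. Apply Theorem \ref{thm:main2}(i) with $\varepsilon/2$ in place of $\varepsilon$ and $\max(M,d)$ in place of $M$, taking $\sigma$ so small that also $(d+2)\sigma\le\varepsilon/2$. The cost is at most
\[
Ck^{\varepsilon/2}\big(k^d+k^{2d-2+\varepsilon/2}\big)\le Ck^{2d-2+\varepsilon},
\]
as claimed. \qed

\end{document}
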